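\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\G}{{\boldsymbol G}}
\newcommand{\F}{{\boldsymbol F}}
\newcommand{\Ex}{{\mathbb E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Operator-valued potentials]{Sharp Decay Conditions for the Absolutely
Continuous Spectrum with Operator-Valued Potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A dimension-free trace formula shows that a Schr\"odinger operator on the
half-line with an operator-valued potential, $\|V(x)\|\le v(x)$ with $v$
non-increasing, keeps its absolutely continuous spectrum if
$\int xv^3dx<\infty$. Whenever this integral diverges, we construct such a
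potential without absolutely continuous spectrum. In particular, Denisov's
operator-valued $L^2$ conjecture is false.
\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $\G$ be a separable Hilbert space, and let
\begin{equation}\label{H}
H=-\frac{d^2}{dx^2}\otimes{\boldsymbol 1}_\G+V(x)
\end{equation}
act in $L^2({\mathbb R}_+,\G)$ with the Dirichlet condition at $0$. The
function $V$ is bounded and strongly measurable, and its values are
self-adjoint operators on $\G$. We ask how fast $\|V(x)\|$ has to decay for
the absolutely continuous (a.c.) spectrum $[0,\infty)$ to survive.

For $\G={\mathbb C}$, Deift and Killip \cite{DK} deduced from the
Buslaev--Faddeev--Zakharov trace formula that $V\in L^2$ suffices. Random
potentials show that the corresponding rate $x^{-1/2}$ is critical
\cite{KU,KLS}. For $\G={\mathbb C}^n$ the trace formula reads
\begin{equation}\label{LW}
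\frac3{2\pi}\int k^2\ln|\det A(k)|\,dk+\sum_l\varkappa_l^3
=\frac3{16}\int\tr V^2\,dx\,,
\end{equation}
where $A(k)$ is the inverse transmission matrix and $-\varkappa_l^2$ are the
eigenvalues of the problem on the line. It is due to Laptev and Weidl
\cite{LW}. Their key observation is that the constants do not depend on $n$,
so that the resulting eigenvalue bounds pass to $\dim\G=\infty$. The
Deift--Killip theorem for finite matrices was proved by Molchanov and Vainberg
\cite{MV}.

In infinite dimensions the operator norm is the natural quantity, because the
multiplication operators which arise from partial differential equations are
not compact. Denisov \cite{D1} conjectured that
\begin{equation}\label{conj}
\int_0^\infty\|V(x)\|^2dx<\infty\quad\Longrightarrow\quad
[0,\infty)\subset\sigma_{\rm ac}(H)\,,
\end{equation}
and proved the conclusion for almost every value of a coupling constant. Later
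he obtained it for a fixed coupling under the assumption
$\|V(x)\|\le C(1+x)^{-\gamma}$ with $\gamma>2/3$, see \cite{D3}. To our
knowledge the range $1/2<\gamma\le2/3$ has remained open.

The motivation for \eqref{conj} was Simon's $L^2$ conjecture in
${\mathbb R}^d$ \cite{S2,D2}, which Becker and Yang \cite{BY} have recently
disproved. Their result does not decide \eqref{conj}, since in polar
coordinates the operator-valued potential contains the unbounded centrifugal
term.

The purpose of this paper is to settle the problem completely for monotone
majorants. Let $\dim\G=\infty$ and let $v\ge0$ be bounded and non-increasing.
We prove the following alternative.

\smallskip
\noindent{\em If
\begin{equation}\label{main}
\int_0^\infty x\,v(x)^3\,dx<\infty\,,
\end{equation}
then for every $V$ with $\|V(x)\|\le v(x)$ the a.c. spectrum of $H$ has
infinite multiplicity almost everywhere on $(0,\infty)$. If \eqref{main}
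fails, then there is a $V$ with $\|V(x)\|\le v(x)$ and
$\sigma_{\rm ac}(H)=\emptyset$.}
\smallskip

These are Theorems \ref{pos} and \ref{neg}. Thus \eqref{conj} is false, already
for $\|V(x)\|\le(1+x)^{-2/3}$. For $v\sim x^{-2/3}(\ln x)^{-\beta}$ the
a.c. spectrum always survives if and only if $\beta>1/3$, which also improves
the positive result of \cite{D3}. Theorem \ref{sch} shows in addition that the
a.c. spectrum can disappear for potentials with
\begin{equation*}
\int_0^\infty\|V(x)\|_q^p\,dx<\infty\,,\qquad \frac1p+\frac1q<1\,,
\end{equation*}
where $\|\cdot\|_q$ is the Schatten norm. So no condition $\|V\|\in L^p$ with
$p>1$ suffices. Nor can the Hilbert--Schmidt norm in \eqref{LW} be replaced,
for this purpose, by any weaker Schatten norm.

Both halves have the same explanation. As the energy varies, a wave which has
travelled a distance $x$ can reach about $s(x)=\int_0^x\|V\|$ different
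directions in $\G$. The trace in \eqref{LW} should therefore be replaced by
$s(x)\|V(x)\|^2$.

In section 1 we prove a trace estimate of this kind, with constants independent
of $\G$. As in \cite{LW}, it comes from a matrix Riccati equation and a shift
of the contour. Thin strips in the complex momentum plane were used for this
problem in \cite{D3}. Section 2 contains the positive result. In section 3 we
build a potential which sends different energies into different channels and
then reflects each channel at its own resonant frequency. The reflection is a
random walk of the type familiar from \cite{KU,KLS}. In section 4 we iterate the
construction in the manner of \cite{P,S1}. None of the results quoted above is
needed in the proofs.

\section{A trace formula in the operator norm}

We fix $I=[a,b]\subset(0,\infty)$ and let $k$ vary in the rectangle
\begin{equation*}
D=\{k:\ \re k\in I,\ 0\le y\le1\}\,,\qquad y=\im k\,.
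\end{equation*}
Unless stated otherwise, constants depend only on $I$. Scalar products are
linear in the first argument. In sections 1 and 2 we write $v(x)=\|V(x)\|$.

\subsection{The reflection operator}
For a solution of
\begin{equation}\label{eq}
-u''+Vu=k^2u+\psi
\end{equation}
put $\alpha=\frac12(u+u'/ik)$, $\beta=\frac12(u-u'/ik)$ and $Q=V/2ik$. Then
$u=\alpha+\beta$ and
\begin{equation}\label{ab}
\alpha'=ik\alpha+Qu-\frac{\psi}{2ik}\,,\qquad
\beta'=-ik\beta-Qu+\frac{\psi}{2ik}\,.
\end{equation}
Moreover,
\begin{equation}\label{flux}
\frac d{dx}\im\langle u',u\rangle=-\im k^2\,\|u\|^2-\im\langle\psi,u\rangle\,.
\end{equation}

Let $\Phi$ be the operator solution with $\psi=0$, $\Phi(0)=0$, $\Phi'(0)=1$,
and let $\Phi_\pm=\frac12(\Phi\pm\Phi'/ik)$. For $u=\Phi h$ we have
$\im\langle u',u\rangle\le0$ by \eqref{flux}. Hence
\begin{equation*}
2|k|\,\|\Phi_-h\|\,\|u\|\ge\im\langle iku-u',u\rangle\ge a\|u\|^2\,,
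\end{equation*}
and so $\|u\|+\|u'\|\le C\|\Phi_-h\|$. It follows that $\Phi_-(x,k)$ is bounded
from below, locally uniformly in $x$. It is invertible at $x=0$, and by
continuity it is invertible for all $x$.

The operator $R=\Phi_+\Phi_-^{-1}$ is therefore continuous in $k\in D$ and
analytic in the interior of $D$. It satisfies $\|R\|\le C$ and, by \eqref{ab},
\begin{equation}\label{ric}
R'=2ikR+(1+R)Q(1+R)\,,\qquad R(0)=-1\,.
\end{equation}
Integrating this equation we find, for $x\ge x_0\ge0$,
\begin{equation}\label{Rb}
\|R(x,k)\|\le Ce^{-2y(x-x_0)}+C\int_{x_0}^xe^{-2y(x-t)}v(t)\,dt\,.
\end{equation}

\subsection{The transmitted amplitude}
Let $\psi\in L^2({\mathbb R}_+,\G)$, and let $u$ be any solution of \eqref{eq}
with $u(0)=0$. By \eqref{ab} and \eqref{ric} the function
$\tau=-2ik(\alpha-R\beta)$ solves
\begin{equation}\label{tau}
\tau'=\bigl(ik+(1+R)Q\bigr)\tau+(1+R)\psi\,,\qquad\tau(0)=0\,.
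\end{equation}
Thus $\tau(x,k)$ does not depend on the choice of $u$, and for every choice
\begin{equation}\label{taub}
\|\tau(x,k)\|\le C\bigl(\|u(x)\|+\|u'(x)\|\bigr)\,.
\end{equation}

We write spectral measures in the variable $k>0$. Thus
$\nu(\Delta)=\|{\mathsf E}_H(\{k^2:k\in\Delta\})\psi\|^2$, and $\nu'$ is the
density of the a.c. part of $\nu$. Let $H_x$ be the operator with the potential
$V\chi_{[0,x]}$, and let $\nu_x$ be the corresponding measure.

Assume that $\supp\psi\subset[0,x]$. For $y>0$ the function
$u=(H_x-k^2)^{-1}\psi$ has $\beta(x)=0$ and $\alpha(x)=-\tau(x,k)/2ik$. These
Cauchy data are continuous up to the real axis, where \eqref{flux} gives
$\im\langle u,\psi\rangle=k\|\alpha(x)\|^2$. Consequently $\nu_x$ is absolutely
continuous, and
\begin{equation}\label{dens}
2\pi\nu_x'(k)=\|\tau(x,k)\|^2\,,\qquad k\in I\,.
\end{equation}

\subsection{Estimates for complex $k$}
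Suppose now that
\begin{equation}\label{ass}
\supp\psi\subset[0,x_0]\,,\qquad\sup_{x\ge x_0}v(x)\le a^2\,,\qquad
\int_{x_0}^\infty v^2dx\le1\,.
\end{equation}
For $x\ge x_0$ put $\sigma(x)=1+\int_{x_0}^xv\,dt$, and define $U(x,k)$ by
\begin{equation*}
U'=(ik+Q)U\,,\qquad U(x_0,k)=1\,.
\end{equation*}
This operator describes propagation without reflection. It is unitary for real
$k$.

\begin{lemma}\label{cx}
Let $L(x,k)=y^{1/2}\|(H_x-k^2)^{-1}\psi\|$. For $x\ge x_0$ and $k\in D$, $y>0$,
\begin{equation}\label{Utau}
\|U^{-1}(x,k)\|\,\|\tau(x,k)\|\le Ce^{Cy\sigma(x)}L(x,k)\,.
\end{equation}
Moreover,
\begin{equation}\label{Lb}
L(x,k)\le Cy^{-1/2}\|\psi\|\,,\qquad
\int_IL(x,\kappa+iy)^2\,d\kappa\le C\|\psi\|^2\,.
\end{equation}
\end{lemma}

\noindent{\bf Proof.}
The bounds \eqref{Lb} follow from the spectral theorem, since
$|E-k^2|\ge a|\sqrt E-k|$ for $E\ge0$ and $|E-k^2|\ge a^2$ for $E<0$.

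The Hermitian part of $ik+Q$ is $-y-yV/2|k|^2$. Hence
\begin{equation}\label{Ub}
\|U^{-1}(x,k)\|\le e^{y(x-x_0)+Cy\sigma(x)}\,.
\end{equation}
Let $u=(H_x-k^2)^{-1}\psi$ and
$F=\|\alpha\|^2-\|\beta\|^2=\re\langle u'/ik,u\rangle$. On $[x_0,x]$ the
equations \eqref{ab} give
\begin{align*}
F'&=-2y(\|\alpha\|^2+\|\beta\|^2)-y|k|^{-2}\langle Vu,u\rangle\\
&\le-2y(1-v/a^2)(\|\alpha\|^2+\|\beta\|^2)\le-2y(1-v/a^2)F\,.
\end{align*}
Since $\beta(x)=0$, we obtain
\begin{equation}\label{Fb}
\|\tau(x,k)\|^2=4|k|^2F(x)\le Ce^{-2y(x-x_0)+Cy\sigma(x)}|F(x_0)|\,.
\end{equation}
With $\zeta=\langle u'(x_0),u(x_0)\rangle$ we have
$F(x_0)=|k|^{-2}(\re k\,\im\zeta-y\re\zeta)$. By \eqref{flux},
$\im\zeta=\im k^2\int_{x_0}^\infty\|u\|^2dx$. Since $\|u''\|\le C\|u\|$ on
$[x_0,x_0+1]$, we also have $|\zeta|\le C\int_{x_0}^{x_0+1}\|u\|^2dx$. Thus
$|F(x_0)|\le CL^2$. Together with \eqref{Ub} and \eqref{Fb} this proves
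\eqref{Utau}. \qed

\subsection{The trace formula}
For $x>x_0$ the equation \eqref{tau} yields the identity
\begin{equation}\label{tf}
\frac{d}{dx}\bigl(U^{-1}\tau\bigr)=U^{-1}RQ\,\tau\,.
\end{equation}
If $\dim\G<\infty$ and $T$ is a fundamental matrix of \eqref{tau}, the same
computation gives $\frac d{dx}\ln\det(U^{-1}T)=\tr RQ$. This corresponds to the
representation of $\ln\det A(k)$ in \cite{LW} as the integral of the trace of a
Riccati solution. We keep \eqref{tf} without taking the determinant, and we
shift the contour by an amount which depends on $x$. Put
\begin{equation*}
\rho(k)=(k-a)^2(b-k)^2\,.
\end{equation*}

\begin{proposition}\label{sum}
Under the conditions \eqref{ass} we have, for all $X\ge x_0$,
\begin{multline}\label{sumrule}
\Bigl\|\int_I\rho(k)\bigl[U^{-1}(X,k)\tau(X,k)-\tau(x_0,k)\bigr]dk\Bigr\|\\
\le C\|\psi\|\Bigl(\sup_{x\ge x_0}v+\int_{x_0}^\infty v^2\sigma\,dx\Bigr).
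\end{multline}
The constant depends only on $I$.
\end{proposition}

\noindent{\bf Proof.}
Fix $x>x_0$ and integrate \eqref{tf} against $\rho$. By Cauchy's theorem we may
replace $I$ by the other three sides of the rectangle of height $1/\sigma(x)$
over $I$. There the exponential factor in \eqref{Utau} is bounded.

On the top side we use \eqref{Rb} and the second bound in \eqref{Lb}. On the
vertical sides we use \eqref{Rb}, the first bound in \eqref{Lb}, and
\begin{equation*}
|\rho(k)|\le Cy^2\,,\qquad\int_0^1y^{3/2}e^{-2yr}dy\le C(1+r)^{-2}\,.
\end{equation*}
The result is
\begin{equation*}
\Bigl\|\frac d{dx}\int_I\rho\,U^{-1}\tau\,dk\Bigr\|
\le C\|\psi\|\,v(x)\Bigl(K(x,x_0)+\int_{x_0}^xK(x,t)v(t)\,dt\Bigr),
\end{equation*}
where
\begin{equation*}
K(x,t)=e^{-2(x-t)/\sigma(x)}+(1+x-t)^{-2}\,.
\end{equation*}
Clearly $\int_{x_0}^xK(x,t)\,dt\le C\sigma(x)$. By \eqref{ass} we have
$\sigma(x)\le\sigma(t)+\sqrt{x-t}$, and therefore
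\begin{equation*}
e^{-2(x-t)/\sigma(x)}\le e^{-(x-t)/\sigma(t)}+e^{-\sqrt{x-t}}\,.
\end{equation*}
Hence $\int_t^\infty K(x,t)\,dx\le C\sigma(t)$. It remains to integrate over
$x\in[x_0,X]$ and to use $2v(x)v(t)\le v(x)^2+v(t)^2$. \qed

\section{Preservation of the absolutely continuous spectrum}

In this section we assume that
\begin{equation}\label{cond}
v(x)\to0\quad\mbox{as}\quad x\to\infty\,,\qquad
\int_0^\infty v(x)^2\Bigl(1+\int_0^xv\,dt\Bigr)dx<\infty\,.
\end{equation}

\subsection{Outgoing wave packets}
Write $\hat\varphi(k)=\int e^{-ikx}\varphi(x)\,dx$. Given $\epsilon>0$, choose
$\varphi\in C_0^\infty(-\infty,0)$ such that
\begin{equation}\label{phi}
\int_I\rho(k)\bigl(|\hat\varphi(k)-1|^2+|\hat\varphi(-k)|^2\bigr)dk<\epsilon\,.
\end{equation}
This is possible because such $\hat\varphi$ are dense in $L^2(I\cup-I)$.
Indeed, the inverse Fourier transform of an element orthogonal to all of them is
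entire and vanishes on a half-line.

\begin{lemma}\label{packet}
Let $g\in\G$ be a unit vector and $\psi(x)=\varphi(x-x_0)g$. Then for all
sufficiently large $x_0$
\begin{equation*}
\int_I\rho\,\bigl(\sqrt{2\pi\nu'}-1\bigr)^2dk<\epsilon\,.
\end{equation*}
\end{lemma}

\noindent{\bf Proof.}
Below, $o(1)$ refers to $x_0\to\infty$. By \eqref{tau} the function
$\tau(x_0,k)$ is bounded on $D$, uniformly in $x_0$. For $y>0$ the bound
\eqref{Rb} shows that $R(x,k)\to0$ as $x\to\infty$, and hence
$\tau(x_0,k)\to\hat\varphi(k)g$. Shifting the contour to the boundary of $D$ and
using dominated convergence, we get
\begin{equation*}
\int_I\rho\,\tau(x_0,k)\,dk=g\int_I\rho\,\hat\varphi\,dk+o(1)\,.
\end{equation*}
By \eqref{cond} the conditions \eqref{ass} hold for large $x_0$, and the right
side of \eqref{sumrule} is $o(1)$. Since $U$ is unitary on $I$, the formula
\eqref{dens} gives, uniformly in $X\ge x_0$,
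\begin{equation}\label{low}
\int_I\rho\sqrt{2\pi\nu_X'}\,dk\ge\re\int_I\rho\,\hat\varphi\,dk-o(1)\,.
\end{equation}

As $X\to\infty$ we have $H_X\to H$ in the strong resolvent sense, and so
$\nu_X\to\nu$ weakly. For every continuous $\chi>0$ on $I$ the inequality
$2\sqrt{\nu_X'}\le\chi\nu_X'+\chi^{-1}$ implies
\begin{equation*}
2\limsup_{X\to\infty}\int_I\rho\sqrt{\nu_X'}\,dk
\le\int_I\rho\chi\,d\nu+\int_I\rho\chi^{-1}dk\,.
\end{equation*}
The infimum of the right side over $\chi$ equals $2\int_I\rho\sqrt{\nu'}\,dk$.
To see this, take $\chi=(\nu')^{-1/2}$ truncated to $[\eta,\eta^{-1}]$, put
$\chi=\eta$ on a null set carrying the singular part of $\nu$, approximate in
$L^1(d\nu+dk)$ by continuous functions, and let $\eta\to0$. Thus \eqref{low}
holds with $\nu$ in place of $\nu_X$.

On the other hand, for non-real $z$ the free resolvent on the line maps
$\varphi$ to an exponentially decaying function. Since $v\to0$, it follows that
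$\langle(H-z)^{-1}\psi,\psi\rangle$ tends, as $x_0\to\infty$, to the
corresponding matrix element of the free resolvent. Therefore
\begin{equation}\label{up}
2\pi\int_I\rho\,\nu'dk\le2\pi\int_I\rho\,d\nu
=\int_I\rho\bigl(|\hat\varphi(k)|^2+|\hat\varphi(-k)|^2\bigr)dk+o(1)\,.
\end{equation}
Expanding the square and using \eqref{low}, \eqref{up} and \eqref{phi}, we
obtain the claim. \qed

\subsection{The positive result}

\begin{theorem}\label{pos}
Let $v(x)=\|V(x)\|$ satisfy \eqref{cond}. Then the a.c. spectrum of $H$ has
multiplicity $\dim\G$ almost everywhere on $(0,\infty)$. The condition
\eqref{cond} holds if $v(x)\to0$ and $\int xv^3dx<\infty$. In particular, it
holds if $\|V\|$ has a non-increasing majorant satisfying \eqref{main}.
\end{theorem}

\noindent{\bf Proof.}
Let $g$ vary in a subspace of $\G$ of finite dimension $n$. For the vectors
$\psi$ of Lemma \ref{packet} we have
$2\pi\nu'(k)=\langle{\mathcal M}(k)g,g\rangle$ with an $n\times n$ matrix
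${\mathcal M}(k)\ge0$. The multiplicity of the a.c. spectrum at $k^2$ is at
least the rank of ${\mathcal M}(k)$ for a.e. $k$.

Apply the lemma to the finitely many unit vectors needed to recover
${\mathcal M}$ by polarization. With the Cauchy--Schwarz inequality we find, for
$\epsilon\le1$ and large $x_0$,
\begin{equation*}
\int_I\rho\,\|{\mathcal M}-1\|\,dk\le C_n\sqrt\epsilon\,.
\end{equation*}
The set of $k\in I$ where the multiplicity is less than $n$ therefore has
$\rho\,dk$-measure at most $C_n\sqrt\epsilon$. Since $\epsilon$ is arbitrary,
it is a null set. The multiplicity of a half-line operator cannot exceed
$\dim\G$, so the first assertion follows.

Let $s(x)=\int_0^xv\,dt$. Hardy's inequality
$\int x^{-2}s^3dx\le27\int xv^3dx$ and H\"older's inequality give
\begin{equation*}
\int_0^\infty v^2s\,dx\le3\int_0^\infty xv^3dx\,,\qquad
\int_1^\infty v^2dx\le\Bigl(\int_1^\infty xv^3dx\Bigr)^{2/3}.
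\end{equation*}
This proves the remaining assertions. \qed

\section{Reflecting potentials}

In this section $k\in I$ is real and $\lambda=1/2k$.

\subsection{The construction}\label{constr}
Let $0<\delta\le1/2$ and $\Lambda\ge1$. A {\em $(\delta,\Lambda)$-scheme}
consists of
\begin{itemize}
\item a non-increasing Lipschitz function $\mu\ge0$ on an interval $[X,Y]$,
\item points $X<x_1<\dots<x_{n+1}=Y$,
\item positive numbers $\epsilon_1,\dots,\epsilon_n$,
\end{itemize}
subject to the following conditions. With $s(x)=\int_X^x\mu\,dt$, $s_j=s(x_j)$
and $\ell_j=x_{j+1}-x_j$, we require
\begin{gather}
\label{c1}\mu(X)\le\delta\,,\qquad\int_X^Y\mu^2dx\le\delta\,,\\
\label{c2}\delta^{-1}\le\ell_j\le\delta s_j\,,\qquad s_{j+1}-s_j\le1\,,\\
\label{c3}\epsilon_j\le\delta\,,\qquad\Lambda\le\sum_j\epsilon_j^2\le\Lambda+1\,.
\end{gather}

We associate with the scheme a random potential on $\G_0=L^2(-1,1)$. Let
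$N=i\,d/d\theta$ with periodic boundary conditions, let
$({\mathcal P}f)(\theta)=f(-\theta)$, and let $e(\theta)=\cos(\pi\theta/2)$.
Then $\|e\|=1$ and ${\mathcal P}e=e$. Since $e(\pm1)=0$, the function
$e^{-it\theta}e$ lies in the domain of $N$, and
\begin{equation}\label{loc}
\|(N-t)e^{-it\theta}e\|=\pi/2\,,\qquad t\in{\mathbb R}\,.
\end{equation}

Let $\Theta$ be the multiplication by $\theta$, compressed to the spectral
subspace $|N|\le m$. Then $\Theta$ has finite rank, $\|\Theta\|\le1$ and
${\mathcal P}\Theta=-\Theta{\mathcal P}$. As $m\to\infty$, it converges strongly
to the multiplication by $\theta$. We fix $m$ so large that
\begin{equation}\label{m}
\|e^{-it\Theta}e-e^{-it\theta}e\|\le\delta\qquad\mbox{for}\quad|t|\le s(Y)/2a\,.
\end{equation}
The choice of $m$ depends only on $I$, $\delta$ and an upper bound for $s(Y)$.

Fix $\chi\in C_0^\infty(0,\infty)$ with $0\le\chi\le1$ and $\chi=1$ on
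$[1/2b,1/2a]$. Let $\phi_1,\dots,\phi_n$ be independent and uniformly
distributed on $[0,2\pi]$. For $x\in[x_j,x_{j+1})$ put
\begin{equation*}
h_j(x,t)=\chi\Bigl(\frac{|t|}{s_j}\Bigr)
\cos\Bigl(\frac{s_j(x-x_j)}{|t|}+\phi_j\Bigr),\qquad
W_1(x)=\frac{\epsilon_j}{\ell_j}\,h_j(x,N)\,{\mathcal P}\,.
\end{equation*}
Let $W_1=0$ elsewhere. Since $h_j$ is even in $t$, the operator $W_1(x)$ is
self-adjoint. Its norm is at most $\epsilon_j/\ell_j$, and its rank is at most
$Cs_j$. Finally let
\begin{equation*}
W(x)=\mu(x)\Theta+W_1(x)\quad\mbox{on }[X,Y]\,,\qquad W=0\quad\mbox{elsewhere}\,.
\end{equation*}
The first term moves a wave of momentum $k$ to the channels
$|N|\approx s(x)/2k$. In these channels the second term oscillates with the
resonant frequency $2k$.

\begin{proposition}\label{refl}
There are $c,C,\delta_0>0$, depending only on $I$, with the following property.
Consider a $(\delta,\Lambda)$-scheme with $\delta\le\delta_0$, and let
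$x_0\le X$ and $k\in I$. Then there is a random angle $\omega$, uniformly
distributed modulo $\pi$, such that the solution of
\begin{equation}\label{ivp}
-u''+Wu=k^2u\,,\qquad u(x_0)=e\cos\omega\,,\qquad u'(x_0)=-ke\sin\omega
\end{equation}
satisfies
\begin{equation}\label{small}
\Ex\bigl(\|u(Y)\|+\|u'(Y)\|\bigr)
\le C\bigl(e^{-c\Lambda}+e^{C\Lambda}\delta^{1/2}\bigr)\,.
\end{equation}
\end{proposition}

The proof occupies the rest of this section. Free propagation from $x_0$ to $X$
only shifts $\omega$, so we may take $x_0=X$. The $O$-estimates below are
uniform in the $\phi_j$.

\subsection{A first order system}
For small $\delta$ the operator $\Pi=(k^2-\mu\Theta)^{1/2}$ is invertible, and
$\Pi=k-\lambda\mu\Theta+O(\mu^2)$. The functions
$u_\pm=\frac12(u\pm(i\Pi)^{-1}u')$ satisfy
\begin{equation*}
u_\pm'=\pm i\Pi u_\pm\pm(2i\Pi)^{-1}W_1(u_++u_-)+\tfrac{\pm1}2\bigl((i\Pi)^{-1}\bigr)'u'\,.
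\end{equation*}
Introduce the unitary operators
\begin{equation*}
Z(x)=\exp\bigl(ik(x-X)-i\lambda s(x)\Theta\bigr)
\end{equation*}
and the vector $\Psi=(Z^{-1}u_+,Zu_-)$. Its norm is comparable to
$\|u\|+\|u'\|$, and
\begin{equation}\label{sys}
\Psi'=({\mathcal B}+{\mathcal E})\Psi\,,\qquad
{\mathcal B}=-i\lambda\begin{pmatrix}Z^{-1}W_1Z&Z^{-1}W_1Z^{-1}\\
-ZW_1Z&-ZW_1Z^{-1}\end{pmatrix}.
\end{equation}
Here $\|{\mathcal E}\|\le C\eta$, where $\eta=|\mu'|+\mu^2+\|W_1\|^2$. Put
$\eta_j=\int_{x_j}^{x_{j+1}}\eta\,dx$. By \eqref{c1}--\eqref{c3},
\begin{equation}\label{eta}
\int_X^{x_1}\eta\,dx\le C\delta\,,\qquad\eta_j\le C\delta\,,\qquad
\sum_j\eta_j\le C\delta\Lambda\,.
\end{equation}

\subsection{A single block}
Let $x\in[x_j,x_{j+1})$. By \eqref{c2} the Lipschitz constant of
$h_j(x,\cdot)$ is $O(\delta)$. Furthermore $|s(x)-s_j|\le1$ and
\begin{equation*}
h_j(x,\pm\lambda s_j)=c_j(x):=\cos\bigl(2k(x-x_j)+\phi_j\bigr)\,.
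\end{equation*}
Hence \eqref{loc} and \eqref{m} give
$h_j(x,N)Z^{\pm1}e=c_jZ^{\pm1}e+O(\delta)$. We also have
${\mathcal P}Z^{\pm1}e=e^{\pm2ik(x-X)}Z^{\mp1}e$. It follows that
\begin{align*}
Z^{\pm1}W_1Z^{\pm1}e&=\frac{\epsilon_j}{\ell_j}
\bigl(c_j\,e^{\pm2ik(x-X)}e+O(\delta)\bigr)\,,\\
Z^{\mp1}W_1Z^{\pm1}e&=\frac{\epsilon_j}{\ell_j}
\bigl(c_j\,e^{\pm2i\lambda s(x)\Theta}e+O(\delta)\bigr)\,.
\end{align*}
In the first line $c_je^{\pm2ik(x-X)}$ is the sum of an oscillating exponential
and the constant $\frac12e^{\mp i\phi_j'}$, where $\phi_j'=\phi_j-2k(x_j-X)$. In
the second line the integral of $c_je^{\pm2i\lambda s\Theta}e$ over any part of
the block is $O(1)$, by an integration by parts and \eqref{c2}.

Define the isometry $\iota:{\mathbb C}^2\to\G_0\oplus\G_0$ by
$\iota(\xi_+,\xi_-)=(\xi_+e,\xi_-e)$, and put
\begin{equation*}
\Sigma_j=\begin{pmatrix}0&-ie^{i\phi_j'}\\ ie^{-i\phi_j'}&0\end{pmatrix},\qquad
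t_j=\frac{\lambda\epsilon_j}2\,,\qquad M_j=e^{t_j\Sigma_j}\,.
\end{equation*}
Since $\ell_j^{-1}\le\delta$, we have shown that
\begin{equation*}
\Delta_j(x):=\int_{x_j}^x\Bigl({\mathcal B}\,\iota-\frac{t_j}{\ell_j}\,\iota\Sigma_j\Bigr)dx'
=O(\delta\epsilon_j)\,,\qquad x_j\le x\le x_{j+1}\,.
\end{equation*}

Let $S(x)$ be the propagator of $\Psi'={\mathcal B}\Psi$ from $x$ to $x_{j+1}$.
Duhamel's formula and an integration by parts yield
\begin{equation*}
S(x_j)\iota-\iota M_j
=\int_{x_j}^{x_{j+1}}S(x)\Delta_j'(x)\,e^{t_j\Sigma_j(x-x_j)/\ell_j}dx
=\Delta_j(x_{j+1})+O(\delta\epsilon_j^2)\,.
\end{equation*}
The propagator $T_j$ of the full system \eqref{sys} across the block differs
from $S(x_j)$ by $O(\eta_j)$. Therefore
\begin{equation}\label{block}
T_j=1+B_j+O(\epsilon_j^2+\eta_j)\,,\qquad
T_j\iota-\iota M_j=D_j+O(\delta\epsilon_j^2+\eta_j)\,,
\end{equation}
where $B_j=\int_{x_j}^{x_{j+1}}{\mathcal B}\,dx=O(\epsilon_j)$ and
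$D_j=\Delta_j(x_{j+1})=O(\delta\epsilon_j)$. All these operators depend only on
the phase $\phi_j$, and $\Ex B_j=0$, $\Ex D_j=0$.

\subsection{Comparison with a scalar random walk}
Fix a unit vector $\xi=(\xi_+,\xi_-)\in{\mathbb C}^2$. Let $u$ be the solution
with
\begin{equation}\label{data}
u(X)=(\xi_++\xi_-)e\,,\qquad u'(X)=ik(\xi_+-\xi_-)e\,.
\end{equation}
Put $\xi_j=M_{j-1}\cdots M_1\xi$ and $d_j=\Psi(x_j)-\iota\xi_j$. Since
${\mathcal B}=0$ on $[X,x_1)$, we have $d_1=O(\delta)$. Also
$\Ex|\xi_j|^2=\prod_{i<j}\cosh2t_i\le e^{C\Lambda}$. By \eqref{block},
\begin{equation*}
d_{j+1}=d_j+(B_jd_j+D_j\xi_j)+r_j\,,
\end{equation*}
where
\begin{equation*}
\|r_j\|\le C(\epsilon_j^2+\eta_j)\|d_j\|+C(\delta\epsilon_j^2+\eta_j)|\xi_j|\,.
\end{equation*}
Given $\phi_1,\dots,\phi_{j-1}$, the term in brackets has mean zero. Hence
\begin{equation*}
\Ex\|d_{j+1}\|^2\le\bigl(1+C(\epsilon_j^2+\eta_j)\bigr)\Ex\|d_j\|^2
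+C(\delta^2\epsilon_j^2+\eta_j)\,\Ex|\xi_j|^2\,.
\end{equation*}
In view of \eqref{c3} and \eqref{eta} this gives
$\Ex\|d_{n+1}\|^2\le Ce^{C\Lambda}\delta$.

Let $M=M_n\cdots M_1$, and let $J$ be the linear map $\xi\mapsto\Psi(Y)$.
Applying the last bound to two basis vectors, we obtain
\begin{equation}\label{comp}
\Ex\|J-\iota M\|\le Ce^{C\Lambda}\delta^{1/2}\,.
\end{equation}

\subsection{Proof of Proposition \ref{refl}}
The matrices $M_j$ have determinant one and preserve the real plane
$\{(z,\bar z):z\in{\mathbb C}\}$. For a unit vector $\xi$ in this plane,
\begin{equation*}
|M_j\xi|^2=\cosh2t_j+\sinh2t_j\,\cos(\phi_j+{\rm const})\,.
\end{equation*}
Taylor's formula gives $\Ex|M_j\xi|^{-1}=1-t_j^2/4+O(t_j^3)$. By independence
and \eqref{c3}, for small $\delta$,
\begin{equation}\label{grow}
\Ex\|M\|^{-1}\le\Ex|M\xi|^{-1}\le\prod_j(1-t_j^2/5)\le e^{-c\Lambda}\,.
\end{equation}

There is a vector $\xi_*=\frac12(e^{i\omega},e^{-i\omega})$ with
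$|M\xi_*|=\|M\|^{-1}|\xi_*|$. The angle $\omega$ is unique modulo $\pi$ unless
$\|M\|=1$, and in that case we choose it uniformly and independently.
Conjugation by ${\rm diag}(e^{i\gamma},e^{-i\gamma})$ shifts all the phases by
the same amount, so it preserves the law of $M$. Thus $\omega$ is uniformly
distributed modulo $\pi$.

For $\xi=\xi_*$ the data \eqref{data} are those of \eqref{ivp}. Since
$\|J\xi_*\|\le\|M\|^{-1}+\|J-\iota M\|$, the bound \eqref{small} follows from
\eqref{comp} and \eqref{grow}. \qed

\section{Absence of the absolutely continuous spectrum}

From now on $\dim\G=\infty$. We say that $V$ is
{\em $(\psi,I,\epsilon)$-singular} if there is an open set
$O\subset{\mathbb R}$ with
\begin{equation*}
|O|<\epsilon\,,\qquad\nu(I\setminus O)<\epsilon\,,
\end{equation*}
where $\nu$ is the spectral measure of $\psi$ for the operator \eqref{H}.

\subsection{One step}
Let $\F\subset\G$ be a subspace of finite dimension. Let $V^0$ be a potential
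which acts in $\F$ and vanishes on $\F^\perp$, and let $\psi$ take values in
$\F$. Suppose that both are supported in $[0,x_0]$. We identify $\G$ with
$\F\otimes\G_0$ in such a way that $h\in\F$ corresponds to $h\otimes e$.

\begin{lemma}\label{step}
Given $I$ and $\epsilon>0$, there are $\Lambda\ge1$ and $\delta_1>0$ with the
following property. For every $(\delta,\Lambda)$-scheme with
$\delta\le\delta_1$ and $X\ge x_0$, the phases can be chosen so that
\begin{equation}\label{new}
V=V^0+{\boldsymbol 1}_\F\otimes W
\end{equation}
is $(\psi,I,\epsilon)$-singular.
\end{lemma}

\noindent{\bf Proof.}
For $k\in I$ and $h\in\F$, let $u_h$ solve $-u''+V^0u=k^2u$ on $[0,x_0]$ with
\begin{equation*}
u_h(x_0)=h\cos\omega\,,\qquad u_h'(x_0)=-kh\sin\omega\,.
\end{equation*}
Write $u_h(0)=\Gamma(\omega,k)h$. Then $\det\Gamma(\omega,k)$ is a trigonometric
polynomial in $\omega$. It does not vanish at $\omega=i$: there
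$\im\langle u_h',u_h\rangle$ is a non-zero constant for $h\ne0$, so that
$u_h(0)\ne0$. Hence $\Gamma$ is invertible for almost all $(\omega,k)$. We can
choose $A$, depending only on $V^0$, $x_0$, $I$ and $\epsilon$, such that the
set
\begin{equation*}
\{(\omega,k)\in[0,\pi]\times I:\ \|\Gamma^{-1}(\omega,k)\|>A\}
\end{equation*}
has measure less than $\epsilon/2$ with respect to $\pi^{-1}d\omega\,dk$.

Let $u^0$ be the solution of \eqref{eq} which vanishes for $x\ge x_0$. It takes
values in $\F$, and $\|u^0(0)\|$ is bounded on $I$. Take $\omega$ and $u$ from
Proposition \ref{refl}, and put $h=-\Gamma^{-1}u^0(0)$. The function which
equals $u^0+u_h$ on $[0,x_0]$ and $h\otimes u$ for $x\ge x_0$ solves \eqref{eq}
with the potential \eqref{new}, and it vanishes at $0$. By \eqref{taub} and
\eqref{dens},
\begin{equation*}
\sqrt{\nu'(k)}\le C'\|\Gamma^{-1}(\omega,k)\|\bigl(\|u(Y)\|+\|u'(Y)\|\bigr)\,,
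\end{equation*}
where $C'$ does not depend on the scheme.

Choose first $\Lambda$ large and then $\delta_1$ small. Since $\omega$ is
uniformly distributed, \eqref{small} and Markov's inequality give
\begin{equation*}
\int_I{\mathbb P}\bigl(\nu'(k)>\epsilon/2|I|\bigr)\,dk<\epsilon\,.
\end{equation*}
By Fubini's theorem there are phases for which the set
$\{k\in I:\nu'(k)>\epsilon/2|I|\}$ has measure less than $\epsilon$. Let $O$ be
an open set of measure less than $\epsilon$ which contains it. Since $\nu=\nu_Y$
is absolutely continuous on $I$, we get $\nu(I\setminus O)\le\epsilon/2$. \qed

\subsection{Iteration}\label{iter}
Let $V^1$ be $(\psi,I,\epsilon)$-singular, with $\|V^1(x)\|\le1$. Then there is
a point $x'$ such that every $V$ with $\|V(x)\|\le1$ and $V=V^1$ on $[0,x']$ is
$(\psi,I,\epsilon)$-singular too. Indeed, for any sequence of such potentials
with $x'\to\infty$ the operators converge in the strong resolvent sense. The
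spectral measures converge weakly, and the measure of the compact set
$I\setminus O$ is upper semicontinuous.

Choose a countable dense subset of $L^2({\mathbb R}_+,\G)$ consisting of
compactly supported functions with finite-dimensional range. Enumerate the
triples $(\psi_i,I_i,\epsilon^{(i)})$, where $\psi_i$ belongs to this set,
$I_i\subset(0,\infty)$ has rational endpoints, and $1/\epsilon^{(i)}$ is a
positive integer.

We start with the zero potential. At the $i$-th step we apply Lemma \ref{step}
to the $i$-th triple and to the potential constructed so far. We take $x_0\ge i$
beyond the supports of this potential and of $\psi_i$, and beyond all the
earlier points $x'$. The new potential has compact support and norm at most one,
and it acts in a finite-dimensional subspace. So the procedure can be continued.

The limit $V$ is $(\psi_i,I_i,\epsilon^{(i)})$-singular for every $i$. Hence the
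spectral measures of a dense set of vectors are singular on $(0,\infty)$, and
$H$ has no a.c. spectrum there.

We take $\delta\le1/(i+1)$ at the $i$-th step. Then $\|V(x)\|\to0$, because
$\|W(x)\|\le\delta+\delta^2$. On every bounded interval $V$ acts in a
finite-dimensional subspace, so $V$ is a relatively compact perturbation. In
particular, the negative spectrum is discrete, and
\begin{equation}\label{end}
\sigma_{\rm ess}(H)=[0,\infty)\,,\qquad\sigma_{\rm ac}(H)=\emptyset\,.
\end{equation}
It remains to supply schemes of the required size, for arbitrary $I$, $\delta$,
$\Lambda$ and $x_0$.

\subsection{Monotone majorants}

\begin{theorem}\label{neg}
Let $\dim\G=\infty$. Let $v\ge0$ be bounded and non-increasing, and suppose that
$\int_0^\infty xv^3dx=\infty$. Then there is a potential $V$, with values of
finite rank and $\|V(x)\|\le v(x)$, for which \eqref{end} holds.
\end{theorem}

\noindent{\bf Proof.}
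Put $v_1=\min\{v,(1+x)^{-3/5}\}$. Then $\int xv_1^3dx=\infty$. This is clear if
$v_1=v$ near infinity. Otherwise there are arbitrarily large $x_*$ with
$v_1\ge(1+x_*)^{-3/5}$ on $[0,x_*]$, and the integral is at least
$\frac12x_*^2(1+x_*)^{-9/5}$.

The function $\mu(x)=\frac12\int_x^{x+1}v_1\,dt$ is positive, non-increasing and
Lipschitz, and
\begin{equation*}
2\mu\le v_1\,,\qquad\mu\in L^2\,,\qquad\int_0^\infty x\mu^3dx=\infty\,.
\end{equation*}
Choose $X\ge x_0$ with $\mu(X)\le\delta$ and $\int_X^\infty\mu^2dx\le\delta$,
and let $s(x)=\int_X^x\mu\,dt$. The bound $2\mu\le(1+x)^{-3/5}$ gives
$\mu s\le1$. From $s(x)\ge(x-X)\mu(x)$ we get
\begin{equation}\label{div}
\int_X^\infty\mu^2s\,dx=\infty\,.
\end{equation}
In particular $s(x)\to\infty$. Define
\begin{equation*}
s(x_1)=\delta^{-2}\,,\qquad\ell_j=\delta s_j\,,\qquad x_{j+1}=x_j+\ell_j\,,\qquad
\epsilon_j=\mu(x_{j+1})\ell_j\,.
\end{equation*}
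Then $\ell_j\ge\delta^{-1}$, and both $\epsilon_j$ and $s_{j+1}-s_j$ are at most
$\mu(x_j)\ell_j\le\delta$. Since $s_{j+1}\le2s_j$, we have
\begin{equation*}
\int_{x_{j+1}}^{x_{j+2}}\mu^2s\,dx\le\mu(x_{j+1})^2\ell_{j+1}s_{j+2}
\le8\delta^{-1}\epsilon_j^2\,.
\end{equation*}
By \eqref{div} the series $\sum\epsilon_j^2$ diverges, and we stop when its
partial sum first reaches $\Lambda$. This gives a $(\delta,\Lambda)$-scheme with
$\|W(x)\|\le2\mu(x)\le v(x)$. The construction of subsection \ref{iter}
completes the proof. \qed

\subsection{Schatten norms}

\begin{theorem}\label{sch}
Let $\dim\G=\infty$, $1<p<\infty$, $1<q\le\infty$ and $1/p+1/q<1$. Then there is
a potential $V$ with
\begin{equation*}
\|V(x)\|\to0\quad\mbox{as}\quad x\to\infty\,,\qquad
\int_0^\infty\|V(x)\|_q^p\,dx<\infty\,,
\end{equation*}
for which \eqref{end} holds.
\end{theorem}

\noindent{\bf Proof.}
We have $\|{\boldsymbol 1}_\F\otimes W\|_q\le\dim\F\,\|W\|_q$, and $\F$ is known
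before the scheme is chosen. It therefore suffices to find
$(\delta,\Lambda)$-schemes with $\int\|W\|_q^p\,dx$ arbitrarily small.

Let $S\ge\delta^{-2}$, let $\mu>0$ be constant, and put
\begin{equation*}
X=x_0\,,\quad x_1=X+S/\mu\,,\quad\ell_j=\delta S\,,\quad\epsilon_j=\delta\,,\quad
n=\lceil\Lambda\delta^{-2}\rceil\,.
\end{equation*}
For sufficiently small $\mu$ we have $s(Y)\le S+1$, and the conditions
\eqref{c1}--\eqref{c3} hold. The operator $W_1(x)$ has norm at most $1/S$ and
rank at most $CS$. Hence
\begin{equation*}
\int\|W_1\|_q^p\,dx\le n\delta\,S^{1-p}(CS)^{p/q}\,,
\end{equation*}
which tends to zero as $S\to\infty$. Fix a large $S$. Then the number $m$ in
\eqref{m}, and with it the finite rank operator $\Theta$, can be fixed
independently of $\mu$. Finally,
\begin{equation*}
\int_X^Y\|\mu\Theta\|_q^p\,dx\le\mu^{p-1}(S+1)\|\Theta\|_q^p\,,
\end{equation*}
which tends to zero as $\mu\to0$. \qed

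\end{document}
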